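\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Thin}{\mathrm{Thin}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vb}{\boldsymbol{\beta}}
\newcommand{\Words}{\textsc{\#Words}}
\newcommand{\Trees}{\textsc{\#Trees}}
\newcommand{\Sum}{\textsc{\#Sum}}
\newcommand{\Nonzeros}{\textsc{\#Nonzeros}}
\newcommand{\Zeros}{\textsc{\#Zeros}}

\title{Approximately Counting the Support of Weighted Automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
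A weighted automaton maps words to elements of a field, and its support consists of the words with a nonzero value.
We give a fully polynomial randomised approximation scheme for the number of words of a given length in the support, over the rationals and over all finite fields.
Such schemes were known for nondeterministic automata, whose runs cannot cancel each other.
The result extends to tree automata, and to sums of a fixed number of branching programs that read their variables in different orders.
We also answer a 1991 question of Grigoriev and Karpinski on sparse polynomials over~$\F_q$.
The number of nonzeros can be approximated in time polynomial in $\log q$ and the size of the polynomial.
For the number of zeros, the exponent of the running time must depend on~$q$, unless Clique has a randomised fixed-parameter algorithm.
\end{abstract}

\section{Introduction}

Once we can decide whether an automaton accepts some word of a given length, it is natural to ask how many such words it accepts.
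For most kinds of automata the exact number is $\#\mathsf{P}$-hard to compute.
The usual goal is therefore a \emph{fully polynomial randomised approximation scheme (FPRAS)}, which achieves relative error~$\eps$ in time polynomial in $1/\eps$ and the size of the input.

For \emph{nondeterministic finite automata (NFAs)} this goal has been reached.
Karp, Luby and Madras~\cite{KLM} treated the special case of DNF formulas.
Gore et al.~\cite{Gore} gave a quasi-polynomial algorithm for NFAs and context-free grammars.
Arenas, Croquevielle, Jayaram and Riveros obtained an FPRAS for NFAs~\cite{ACJR1} and for tree automata~\cite{ACJR2}.
Meel and de~Colnet reduced the running time for NFAs~\cite{MC1} and gave an FPRAS for grammars~\cite{MC2}.
All these algorithms use the fact that the language is a \emph{union} of simpler languages: one accepting run suffices, whatever the other runs do.

In \emph{weighted automata} over a field, runs can cancel.
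The model includes parity automata, which accept when the number of accepting runs is odd, and differences of probabilistic automata.
It also includes noncommutative and read-once oblivious algebraic branching programs, whose support is the set of their monomials.
Emptiness of the support can be decided in polynomial time by computing a basis of the reachable vectors~\cite{Sch,Tzeng,RS}.
However, the support can be exponentially more succinct than any NFA, so the algorithms above do not apply.
To our knowledge, no FPRAS for its size was known over any field.

One case with cancellation has a long history: polynomials over a finite field~$\F_q$ that are given as a list of monomials.
Karpinski and Luby~\cite{KL} gave an FPRAS for $q=2$.
Grigoriev and Karpinski~\cite{GK} approximated the numbers of zeros and nonzeros for every fixed~$q$.
The exponent of their running time grows with~$q$, and they asked whether this dependence can be removed.

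We consider the following problems, over $\Q$ or over a finite field that is part of the input. Lengths and tree sizes are given in unary.
\begin{itemize}
\item $\Words$: count the words of length~$n$ in the support of a weighted automaton.
\item $\Trees$: count the trees with $n$ nodes in the support of a weighted tree automaton.
\item $\Sum_c$: count the inputs on which a sum of $c$ read-once oblivious branching programs is nonzero. Each program has its own variable order.
\item $\Nonzeros$ and $\Zeros$: count the points of $\F_q^n$ at which a sparse polynomial is nonzero, respectively zero.
\end{itemize}
Section~\ref{sec:words} gives an FPRAS for $\Words$.
Sections~\ref{sec:trees} and~\ref{sec:orders} extend it to $\Trees$ and $\Sum_c$.
Section~\ref{sec:sparse} answers the question of Grigoriev and Karpinski, positively for nonzeros and negatively for zeros.
Table~\ref{tab:results} lists the results. Three elementary lemmas are proved in the appendix.

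\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
Problem & Result & Theorem\\
\hline\hline
$\Words$ & FPRAS & \ref{thm:words}\\
$\Trees$ & FPRAS & \ref{thm:trees}\\
$\Sum_c$ & FPRAS for every fixed $c$ & \ref{thm:orders}\\
$\Nonzeros$ & FPRAS, polynomial in $\log q$ & \ref{thm:nonzeros}\\
$\Zeros$ & positivity is $\mathsf{NP}$-hard, and $\mathsf{W}[1]$-hard in $q$ & \ref{thm:zeros}\\
\hline
\end{tabular}
\caption{Overview of the results. The first three rows hold over $\Q$ and over finite fields.}
\label{tab:results}
\end{table}

The emptiness test keeps one basis of the reachable vectors.
Our algorithm extracts a sequence of bases, and samples the vectors of the $j$th basis at a rate proportional to~$1/j$.
The ingredients of this compression step are known.
Repeated extraction of bases appears for graphs in~\cite{NI}, and in the sparsification of linear codes by Khanna, Putterman and Sudan~\cite{KPS1,KPS2}.
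Sampling according to the largest possible share of an item is sensitivity sampling~\cite{LS}, and such shares were bounded by peeling in~\cite{VX}.
Compression inside a dynamic program is used in parameterised counting~\cite{LSZ} and for the total variation distance~\cite{FLL,BCFM,Fu}.
The latter is a sum of absolute values, which does not control the number of nonzero terms.
Our contribution is to show that these tools suffice for counting in the presence of cancellation, including settings where the relevant vector space or the alphabet is exponentially large (Sections~\ref{sec:orders} and~\ref{sec:sparse}).

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base~$2$.
For a statement $\varphi$, the value $[\varphi]$ is $1$ if $\varphi$ holds and $0$ otherwise.
The field $\F$ is either $\Q$ or a finite field, given by a prime and an irreducible polynomial.
Elements of $\F^d$ are rows; columns are set in boldface.
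The \emph{support} of a function~$f$ is $\supp(f)=\{x : f(x)\ne0\}$.

A \emph{program} of length~$n$ and width~$d$ over an alphabet~$\Sigma$ consists of a row $\alpha\in\F^d$, a column~$\vb$, and matrices $M_t(a)\in\F^{d\times d}$ for $1\le t\le n$ and $a\in\Sigma$.
It computes
\[
f(a_1\cdots a_n)=\alpha M_1(a_1)\cdots M_n(a_n)\vb .
\]
A \emph{weighted automaton} with $d$ states is the special case where $M_t$ does not depend on~$t$.
We also allow rational \emph{letter weights} $\lambda_t(a)\ge0$.
The \emph{mass} of~$f$ is
\[
\sum_{a_1\cdots a_n\in\supp(f)}\lambda_1(a_1)\cdots\lambda_n(a_n).
\]
With unit letter weights this is $|\supp(f)|$.

An FPRAS for a quantity $Z\ge0$ takes an instance and $0<\eps\le1$.
With probability at least $3/4$ it returns a number in $[(1-\eps)Z,(1+\eps)Z]$, and it runs in time polynomial in $1/\eps$ and the size of the instance.
The median of $O(\log(1/\delta))$ independent runs has failure probability at most~$\delta$.
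We allow uniform choices from finite ranges; fair coins simulate them with negligible error.

A \emph{list} $P$ is a finite sequence of \emph{items} $(v,\omega)$, with a vector $v\in\F^d$ and a rational weight $\omega>0$.
For a column~$\vy$ we put
\[
P(\vy)=\sum_{(v,\omega)\in P}\omega\cdot[v\vy\ne0].
\]

We need two standard facts about sampling.
The first estimates a sum from few of its terms, given an upper bound on the share of each term.

\begin{lemma}\label{lem:sample}
Let $k,m\ge1$ be integers, and let $s_1,\dots,s_m\ge0$ be rationals with sum~$S$.
In polynomial time one can draw random numbers $\xi_1,\dots,\xi_m$, each either $0$ or a power of two between $1$ and~$m$, such that the following hold.
\begin{enumerate}
\item At most $2k(S+1)+\log m$ of the $\xi_i$ are nonzero.
\item Let $x_1,\dots,x_m\ge0$ be fixed reals with sum~$Z$ such that $x_i\le s_iZ$ for all~$i$.
Then $X=\sum_i\xi_ix_i$ satisfies, for all $0<\eta\le1$,
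\begin{equation}\label{eq:sample}
\E X=Z,\qquad \Var X\le Z^2/k,\qquad \Pr(|X-Z|>\eta Z)\le2e^{-\eta^2k/3}.
\end{equation}
\end{enumerate}
\end{lemma}

The second bounds the error after repeated sampling.

\begin{lemma}\label{lem:martingale}
Let $Z_0\ge0$ be a constant and let $Z_1,\dots,Z_n\ge0$ be produced by $n$ random steps.
Suppose that, conditioned on the first $t-1$ steps, $Z_t$ has mean $Z_{t-1}$ and variance at most $Z_{t-1}^2/k$, where $k\ge n$.
Then $\Pr(|Z_n-Z_0|>\eps Z_0)\le 2n/(k\eps^2)$.
\end{lemma}

\section{Counting Words}\label{sec:words}

The goal of this section is an FPRAS for the mass of a program, and hence for $\Words$.

Two examples show what has to be overcome.
First, the inner product $\sum_{t=1}^n a_tb_t$ over~$\F_2$, read in the order $a_1\cdots a_nb_1\cdots b_n$, has a program of width~$n$.
Every NFA for its support has $2^{\Omega(n)}$ states~\cite{KN}, so we cannot translate programs into NFAs.
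Second, consider the following function on $\{0,1\}^{2n}$ over~$\Q$:
\[
f(a_1\cdots a_{2n})=[a_1\cdots a_n=1^n]+[a_{n+1}\cdots a_{2n}=1^n].
\]
Every prefix of length~$n$ extends to a word in the support, but the single prefix $1^n$ accounts for more than half of the support.
A uniform sample of prefixes will miss it.
In the natural program of width~$2$, however, this prefix reaches the vector $(1,1)$, while all the others reach $(0,1)$.
So it can be recognised by linear independence.

Algorithm~\ref{alg:layers} turns this observation into a score for every item of a list.

\begin{algorithm}[h]
\DontPrintSemicolon
\KwIn{items $(v_1,\omega_1),\dots,(v_m,\omega_m)$ with nonzero vectors}
reorder the items so that $\omega_1\ge\dots\ge\omega_m$\;
$B_1,\dots,B_m:=\emptyset$\;
\For{$i=1,\dots,m$}{
 $\ell_i:=$ the least $j$ such that $v_i$ is not in the span of $\{v_b : b\in B_j\}$\;
 add $i$ to $B_{\ell_i}$\;
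}
\caption{Dividing a list into layers $B_1,B_2,\dots$}
\label{alg:layers}
\end{algorithm}

\begin{lemma}\label{lem:layers}
Let $Q$ be the input list of Algorithm~\ref{alg:layers}.
\begin{enumerate}
\item We have $\sum_i1/\ell_i\le d\log(2m)$.
\item If $j<\ell_i$, then $v_i$ is a linear combination of vectors $v_b$ with $b\in B_j$ and $\omega_b\ge\omega_i$.
\item If $v_i\vy\ne0$, then $\ell_i\omega_i\le Q(\vy)$.
\item The algorithm can be implemented with $O(md^2\log(2m))$ field operations.
\end{enumerate}
\end{lemma}
\begin{proof}
The vectors in a layer are linearly independent, so each layer has at most $d$ items.
Thus $\sum_i1/\ell_i\le d(1+\ln m)$, which gives item~1.

Item~2 holds because $v_i$ was in the span of layer~$j$ when $i$ was processed.
At that time the layer contained only items of weight at least~$\omega_i$.

Suppose $v_i\vy\ne0$.
By item~2, every layer $j<\ell_i$ contains an index~$b$ with $v_b\vy\ne0$ and $\omega_b\ge\omega_i$.
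Together with $i$ itself, these are $\ell_i$ distinct items, each contributing at least $\omega_i$ to $Q(\vy)$.
This proves item~3.

A vector enters layer $j+1$ only if it lies in the span of layer~$j$.
So the spans of the layers always form a decreasing chain, and $\ell_i$ can be found by binary search.
If each span is stored in reduced echelon form, a membership test and an insertion each take $O(d^2)$ operations.
\end{proof}

For a list $Q$ and an integer $k\ge1$ we define a random list $\Thin_k(Q)$ as follows.
Delete the items with vector zero, which does not change any value $Q(\vy)$.
If no item is left, return the empty list.
Otherwise run Algorithm~\ref{alg:layers} and apply Lemma~\ref{lem:sample} with $s_i=1/\ell_i$.
Return the items $(v_i,\xi_i\omega_i)$ with $\xi_i\ne0$.

\begin{lemma}\label{lem:thin}
Let $Q$ have at most $m$ items, and let $P=\Thin_k(Q)$.
\begin{enumerate}
\item The list $P$ has at most $5kd\log(2m)$ items.
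\item Fix finitely many columns $\vy_h$ and reals $c_h\ge0$.
Then $Z=\sum_hc_hQ(\vy_h)$ and $X=\sum_hc_hP(\vy_h)$ satisfy~\eqref{eq:sample}.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:sample} and~\ref{lem:layers}, the number of items is at most
\[
2k(d\log(2m)+1)+\log m\le5kd\log(2m).
\]
For item~2 put $x_i=\omega_i\sum_hc_h[v_i\vy_h\ne0]$.
Then $Z=\sum_ix_i$ and $X=\sum_i\xi_ix_i$.
Lemma~\ref{lem:layers}(3) gives $\ell_i\omega_i[v_i\vy_h\ne0]\le Q(\vy_h)$ for all~$h$.
Multiplying by $c_h$ and summing over~$h$ yields $\ell_ix_i\le Z$.
So Lemma~\ref{lem:sample}(2) applies.
\end{proof}

The columns $\vy_h$ occur only in the analysis.
We may therefore take one column for each of the exponentially many suffixes.
This leads to Algorithm~\ref{alg:words}.

\begin{algorithm}[h]
\DontPrintSemicolon
$k:=\lceil8n/\eps^2\rceil$;\quad $P_0:=$ the list with the single item $(\alpha,1)$\;
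\For{$t=1,\dots,n$}{
 $Q_t:=$ the list of all $(vM_t(a),\,\omega\lambda_t(a))$ with $(v,\omega)\in P_{t-1}$, $a\in\Sigma$, $\lambda_t(a)>0$\;
 $P_t:=\Thin_k(Q_t)$\;
}
\Return $P_n(\vb)$\;
\caption{Estimating the mass of a program.}
\label{alg:words}
\end{algorithm}

\begin{theorem}\label{thm:words}
Algorithm~\ref{alg:words} is an FPRAS for the mass of a program.
It uses
\[
O\big(n^2d^3|\Sigma|\,\eps^{-2}\log^2(2nd|\Sigma|/\eps)\big)
\]
field operations.
In particular, $\Words$ has an FPRAS.
\end{theorem}
\begin{proof}
For a suffix $u=a_{t+1}\cdots a_n$ let
\[
\vy_u=M_{t+1}(a_{t+1})\cdots M_n(a_n)\vb
\qquad\text{and}\qquad
c_u=\lambda_{t+1}(a_{t+1})\cdots\lambda_n(a_n).
\]
Define $Z_t=\sum_{u\in\Sigma^{n-t}}c_uP_t(\vy_u)$.
Then $Z_0$ is the mass of the program, and $Z_n$ is the output.
By the definition of~$Q_t$,
\[
\sum_{u\in\Sigma^{n-t}}c_uQ_t(\vy_u)=Z_{t-1}.
\]
By Lemma~\ref{lem:thin}(2), conditioned on the first $t-1$ rounds, $Z_t$ has mean $Z_{t-1}$ and variance at most $Z_{t-1}^2/k$.
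Lemma~\ref{lem:martingale} now bounds the failure probability by $2n/(k\eps^2)\le1/4$.

For the running time, let $p=2kd|\Sigma|\ge2$ and $K=\lceil40kd\log p\rceil$.
Then $2|\Sigma|K\le41p^2$, and so $5kd\log(2|\Sigma|K)\le K$.
By induction and Lemma~\ref{lem:thin}(1), every $P_t$ has at most $K$ items and every $Q_t$ has at most $|\Sigma|K$.
Lemma~\ref{lem:layers}(4) gives the stated number of operations.

Every vector that occurs has the form $\alpha M_1(a_1)\cdots M_t(a_t)$.
Over~$\Q$, these vectors and the reduced echelon forms of their spans have polynomial bit size.
Every weight is a product of at most $n$ letter weights and at most $n$ integers bounded by $|\Sigma|K$.
Hence the algorithm runs in polynomial time.
\end{proof}

Fixing the first letter of a program gives a shorter program.
By the standard reduction of~\cite{JVV}, one can therefore also sample almost uniformly from a nonempty support.
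We record some further consequences.

\begin{corollary}\label{cor:applications}
Each of the following quantities has an FPRAS:
\begin{enumerate}
\item the number of words of length~$n$ on which an NFA has an odd number of accepting runs;
\item the number of words of length~$n$ accepted by an NFA~$A$ and rejected by an unambiguous automaton~$U$;
\item the number of monomials of a homogeneous noncommutative algebraic branching program, or of a read-once oblivious one with degrees given in unary.
\end{enumerate}
\end{corollary}
\begin{proof}
For item~1, read the transition matrices over~$\F_2$.
For item~2, let $f_A$ and $f_U$ count accepting runs over~$\Q$.
The words in question form the support of $f_A\cdot(1-f_U)$, which has a weighted automaton of polynomial size by the product construction.
For item~3, let $M_t(a)$ be the matrix of coefficients in layer~$t$ of the variable~$a$ in the noncommutative case, and of the $a$th power of that layer's variable in the read-once case.
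\end{proof}

Item~2 does not follow from the FPRAS for NFAs by complementing~$U$, since the complement may need a superpolynomial NFA~\cite{Raskin}.

\section{Counting Trees}\label{sec:trees}

We now turn to $\Trees$.
Here a list is used for both children of a node, so it is no longer independent of the columns against which it is evaluated.
We therefore need a guarantee for all columns at once.
The next lemma is a weak form of code sparsification~\cite{KPS1,KPS2}, which we prove over an arbitrary field.

\begin{lemma}\label{lem:forall}
Let $Q$ have at most $m$ items, let $P=\Thin_k(Q)$, and let $0<\eta\le1$.
With probability at least $1-2(m+1)^de^{-\eta^2k/3}$, all columns $\vy$ satisfy
\[
(1-\eta)Q(\vy)\le P(\vy)\le(1+\eta)Q(\vy).
\]
\end{lemma}
\begin{proof}
Both $Q(\vy)$ and $P(\vy)$ depend on $\vy$ only through the set $I=\{i : v_i\vy=0\}$.
Choose a basis among the vectors indexed by~$I$.
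Then $I$ consists exactly of the indices whose vectors lie in the span of this basis.
So there are at most $(m+1)^d$ possible sets~$I$.
Apply Lemma~\ref{lem:thin}(2) to one column for each set, and take a union bound.
\end{proof}

Let $\Sigma$ be a ranked alphabet with symbols of arity $0$, $1$ and~$2$.
A \emph{weighted tree automaton} with $d$ states consists of a column~$\vb$ and, for each symbol~$a$ of arity~$r$, a multilinear map $\mu_a:(\F^d)^r\to\F^d$, given by its coefficients.
Trees are evaluated by
\[
\mu(a(\tau_1,\dots,\tau_r))=\mu_a(\mu(\tau_1),\dots,\mu(\tau_r)).
\]
The support consists of the trees $\tau$ with $\mu(\tau)\vb\ne0$.

\begin{theorem}\label{thm:trees}
The problem $\Trees$ has an FPRAS.
\end{theorem}
\begin{proof}
For a unary symbol~$a$, let $a(P)$ be the list of all $(\mu_a(v),\omega)$ with $(v,\omega)\in P$.
For a binary symbol~$a$, let $a(P,P')$ be the list of all $(\mu_a(v,v'),\omega\omega')$ with $(v,\omega)\in P$ and $(v',\omega')\in P'$.

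We compute lists $P_h=\Thin_k(Q_h)$ for $h=1,\dots,n$ and output $P_n(\vb)$.
The list $Q_1$ has an item $(\mu_a,1)$ for each symbol of arity~$0$.
For $h>1$, the list $Q_h$ is the concatenation of the lists $a(P_{h-1})$ for unary~$a$, and $a(P_i,P_j)$ for binary~$a$ and $i,j\ge1$ with $i+j=h-1$.

Put $\eta=\eps/(2n)$.
For an integer $\Lambda\ge1$ let
\[
k=\big\lceil3\eta^{-2}\big(d(\Lambda+1)+\log(8n)\big)\big\rceil
\qquad\text{and}\qquad K=5kd(\Lambda+1).
\]
Take the least $\Lambda$ with $|\Sigma|nK^2\le2^\Lambda$.
The left side is polynomial in $\Lambda$, $n$, $d$, $|\Sigma|$ and $1/\eps$, so $\Lambda=O(\log(2nd|\Sigma|/\eps))$.
By induction, $Q_h$ has at most $2^\Lambda$ items and $P_h$ has at most~$K$.
Each vector in $P_h$ is the value of a tree with $h$ nodes, and each weight is at most $2^{h\Lambda}$.
So the running time is polynomial.
By Lemma~\ref{lem:forall}, with probability at least $3/4$ all $n$ thinning steps preserve all values up to a factor $1\pm\eta$.
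Assume that they do.

Let $T_h$ be the list with an item $(\mu(\tau),1)$ for every tree $\tau$ with $h$ nodes.
Write $P\approx_hT$ if $(1-\eta)^hT(\vy)\le P(\vy)\le(1+\eta)^hT(\vy)$ for all~$\vy$.
We claim that $P_h\approx_hT_h$.

For fixed $v'$ and $\vy$, the map $v\mapsto\mu_a(v,v')\vy$ is linear.
Hence $a(P,P')(\vy)$ is a nonnegative combination of values of~$P$, with columns and coefficients that do not depend on~$P$.
The same holds for the second argument and for unary symbols.
Replacing one argument at a time, the induction hypothesis gives
\[
a(P_i,P_j)\approx_{i+j}a(T_i,T_j)
\qquad\text{and}\qquad
a(P_{h-1})\approx_{h-1}a(T_{h-1}).
\]
Thus $Q_h\approx_{h-1}T_h$, which also holds for $h=1$.
Thinning contributes one more factor, and the claim follows.

Finally, $T_n(\vb)$ is the number we want, and $(1\pm\eta)^n$ lies in $[1-\eps,1+\eps]$.
\end{proof}

\section{Different Variable Orders}\label{sec:orders}

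So far all runs have read the input in the same order.
An \emph{ordered program} is a program together with a permutation~$\pi$ of $\{1,\dots,n\}$.
On input $a_1\cdots a_n$ it evaluates the program on $a_{\pi(1)}\cdots a_{\pi(n)}$.
The problem $\Sum_c$ asks for $|\supp(H)|$, where $H=F_1+\dots+F_c$ and each $F_h$ is an ordered program of width at most~$d$.

Such a sum can require exponential width in every single order, so Theorem~\ref{thm:words} does not apply directly.
We follow an idea from identity testing~\cite{GKST}: a linear dependency among restrictions of~$F_1$ eliminates $F_1$ from the sum.
We use the remaining, shorter sums to compute sampling probabilities.

Rename the variables so that $F_1$ reads them in the order $1,\dots,n$.
For $u\in\Sigma^t$, let $H|_u$ be the function obtained by fixing the first $t$ variables to~$u$, and let $N(u)=|\supp(H|_u)|$.
Let $v(u)\in\F^d$ be the vector that $F_1$ reaches on~$u$.
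Then $F_1|_u$ depends linearly on~$v(u)$.
Each $F_h|_u$ is an ordered program of width at most~$d$, in an order that depends only on $h$ and~$t$.
Consequently, a linear combination of $d+1$ functions $F_h|_u$, with the same $h$ and~$t$, is an ordered program of width at most $d(d+1)$.

Consider prefixes $u_1,\dots,u_m\in\Sigma^t$ with weights $\omega_i>0$.
Put $x_i=\omega_iN(u_i)$ and $Z=\sum_ix_i$.
Run Algorithm~\ref{alg:layers} on those items $(v(u_i),\omega_i)$ whose vector is nonzero.
For $j<\ell_i$, use Lemma~\ref{lem:layers}(2) to write $v(u_i)=\sum_b\gamma_bv(u_b)$, where $b$ ranges over indices in~$B_j$ with $\omega_b\ge\omega_i$.
Define the \emph{residual}
\[
R_{ij}=H|_{u_i}-\sum_b\gamma_bH|_{u_b}.
\]
The terms from $F_1$ cancel, so $R_{ij}$ is a sum of $c-1$ ordered programs of width at most $d(d+1)$.
If $v(u_i)=0$, then $H|_{u_i}$ itself is such a sum.
Define
\[
(r_i,\,g_i)=
\begin{cases}
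\big(N(u_i),\ 0\big)&\text{if }v(u_i)=0,\\[2pt]
\big(0,\ 2\big)&\text{if }\ell_i=1,\\[2pt]
\Big(\frac1{\ell_i-1}\sum_{j<\ell_i}|\supp(R_{ij})|,\ \frac2{\ell_i}\Big)&\text{if }\ell_i\ge2.
\end{cases}
\]
Let $G=\sum_ig_i$.
By Lemma~\ref{lem:layers}(1) we have $G\le2d\log(2m)$.

\begin{lemma}\label{lem:residual}
Suppose $r_i/2\le\tilde r_i\le2r_i$ for all~$i$.
Let $\tilde R=\sum_i\omega_i\tilde r_i$ and
\[
s_i=g_i+4(1+G)\,\omega_i\tilde r_i/\tilde R,
\]
where the second term is omitted if $\tilde R=0$.
Then $x_i\le s_iZ$ for all~$i$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq:residual}
|x_i-\omega_ir_i|\le g_iZ.
\end{equation}
This is immediate if $v(u_i)=0$ or $\ell_i=1$.
Otherwise let $j<\ell_i$.
The functions $R_{ij}$ and $H|_{u_i}$ agree outside the supports of the $H|_{u_b}$ that occur in the definition of~$R_{ij}$.
Since $\omega_i\le\omega_b$ for these~$b$,
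\[
\big|x_i-\omega_i|\supp(R_{ij})|\big|\le\omega_i\sum_bN(u_b)\le\sum_{b\in B_j}x_b .
\]
The layers are disjoint, so averaging over $j<\ell_i$ gives $|x_i-\omega_ir_i|\le Z/(\ell_i-1)\le g_iZ$.

Summing~\eqref{eq:residual} over $i$ yields $\sum_i\omega_ir_i\le(1+G)Z$, and hence $\tilde R\le2(1+G)Z$.
Using~\eqref{eq:residual} once more, $x_i\le g_iZ+2\omega_i\tilde r_i\le s_iZ$.
\end{proof}

\begin{theorem}\label{thm:orders}
For every fixed $c$, the problem $\Sum_c$ has an FPRAS.
\end{theorem}
\begin{proof}
We use induction on~$c$. The case $c=1$ is Theorem~\ref{thm:words}.

Let $c>1$ and $k=\lceil16n/\eps^2\rceil$.
We maintain weighted prefixes, starting from the empty prefix with weight~$1$.
Each of the $n$ rounds does the following.
\begin{enumerate}
\item Extend every prefix by every letter, keeping its weight. Let $m$ be the number of resulting prefixes.
\item Compute estimates $\tilde r_i\ge0$ by at most $m^2$ calls to the scheme for $\Sum_{c-1}$. Each call has relative error $1/2$ and failure probability at most $1/(8nm^2)$. Functions with no variables left are evaluated directly.
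\item Apply Lemma~\ref{lem:sample} to the scores $s_i$ from Lemma~\ref{lem:residual}. Multiply $\omega_i$ by~$\xi_i$, and delete the prefixes of weight zero.
\end{enumerate}
The output is the total weight of the remaining words that lie in $\supp(H)$; it is $0$ if no prefix remains.

Whatever the estimates are, $\sum_is_i\le5G+4$.
So at most $31kd\log(2m)$ prefixes survive a round.
As in Theorem~\ref{thm:words}, their number stays in $O(kd\log(2kd|\Sigma|))$.
There are polynomially many recursive calls, and by Cramer's rule their instances have polynomial bit size.
Since $c$ is fixed, the running time is polynomial.

For the analysis, consider an ideal process in which every estimate that misses its error bound is replaced by the exact value.
It differs from the real process with probability at most~$1/8$.
Let $Z_t$ be the sum of $\omega N(u)$ over the weighted prefixes of the ideal process after round~$t$.
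Then $Z_0=|\supp(H)|$, and $Z_n$ is the output.
Step~1 preserves this sum.
By Lemmas~\ref{lem:residual} and~\ref{lem:sample}, conditioned on everything before step~3 of round~$t$, the value $Z_t$ has mean $Z_{t-1}$ and variance at most $Z_{t-1}^2/k$.
By Lemma~\ref{lem:martingale}, the ideal process fails with probability at most~$1/8$.
\end{proof}

\begin{corollary}
There is an FPRAS for the number of inputs on which two ordered binary decision diagrams disagree, even if their variable orders differ.
\end{corollary}
\begin{proof}
Each diagram is an ordered program over~$\F_2$, and they disagree exactly on the support of their sum.
\end{proof}

In contrast, it is $\mathsf{NP}$-complete to decide whether some input is accepted by the first diagram and rejected by the second~\cite{FHS}.

\section{Sparse Polynomials}\label{sec:sparse}

A \emph{sparse polynomial} over $\F_q$ is given as a sum of $s$ terms,
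\[
f=\sum_{i=1}^s\gamma_i\,x_1^{e_{i1}}\cdots x_n^{e_{in}},
\]
with exponents in binary.
It is computed by a program of width~$s$ over the alphabet~$\F_q$.
Take $\alpha=(\gamma_1,\dots,\gamma_s)$, let $M_t(a)$ be the diagonal matrix with entries $a^{e_{it}}$ (where $0^0=1$), and let $\vb$ be the all-ones column.
Theorem~\ref{thm:words} thus approximates $\Nonzeros$ in time polynomial in~$q$ and the size of~$f$.
To replace $q$ by $\log q$ we sample the alphabet, using the following well-known fact.

\begin{lemma}\label{lem:univariate}
A univariate polynomial over $\F_q$ with at most $s$ terms either vanishes on all of $\F_q\setminus\{0\}$, or is nonzero on at least $(q-1)/s$ of its elements.
\end{lemma}

\begin{theorem}\label{thm:nonzeros}
The problem $\Nonzeros$ has an FPRAS. Its running time is polynomial in $n$, $s$, $\log q$, $1/\eps$ and the bit size of the exponents.
\end{theorem}
\begin{proof}
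Let $r=\lceil144ns/\eps^2\rceil$.
For $t=1,\dots,n$, replace the domain of $x_t$ by $r+1$ weighted letters.
These are the element $0$, with weight~$1$, and $r$ independent uniform elements of $\F_q\setminus\{0\}$, each with weight $(q-1)/r$.
Repeated elements count as different letters.
Let $Z_t$ be the mass of~$f$ after the first $t$ domains have been replaced.
Then $Z_0$ is the number of nonzeros of~$f$.

Condition on the first $t-1$ replacements.
Call an assignment to all variables other than~$x_t$ a \emph{context}; its weight is the product of its letter weights.
Let $W(a)$ be the total weight of the contexts in which $f$ is nonzero for $x_t=a$.
Let $W_*$ be the total weight of the contexts in which $f$ is nonzero for some $x_t\ne0$.
In each context, $f$ is a polynomial in $x_t$ with at most $s$ terms.
By Lemma~\ref{lem:univariate}, every $a\ne0$ satisfies
\[
(q-1)W(a)\le(q-1)W_*\le s\sum_{a'\ne0}W(a').
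\]
Let $Y=(q-1)W(a)$ for a uniform $a\ne0$.
The inequality says that $0\le Y\le s\,\E Y$, so $\Var Y\le s(\E Y)^2$.
Now $Z_{t-1}=W(0)+\E Y$, and $Z_t$ is $W(0)$ plus the average of $r$ independent copies of~$Y$.
Hence $Z_t$ has mean $Z_{t-1}$ and variance at most $(s/r)Z_{t-1}^2$.

By Lemma~\ref{lem:martingale} with $k=r/s$, the value $Z_n$ is within a factor $1\pm\eps/3$ of~$Z_0$ with probability at least~$7/8$.
Moreover, $Z_n$ is the mass of a program of width~$s$ over $r+1$ letters, whose matrices can be computed by repeated squaring.
Approximate it by Theorem~\ref{thm:words}, with error $\eps/3$ and failure probability~$1/8$.
\end{proof}

The zeros of $f$ form the support of $1-f^{q-1}$.
If $f$ has a program of width~$d$, then this function has one of width $d^{q-1}+1$, by Kronecker products.
For fixed~$q$, Theorem~\ref{thm:words} therefore approximates the number of zeros of any program over~$\F_q$, which extends the result of~\cite{GK}.
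The next theorem shows that the growth of the exponent cannot be avoided here, even for sparse polynomials.

\begin{theorem}\label{thm:zeros}
Deciding whether a sparse polynomial over $\F_q$ has a zero is $\mathsf{NP}$-hard when the prime~$q$ is given in unary, and $\mathsf{W}[1]$-hard with parameter~$q$.
\end{theorem}
\begin{proof}
We reduce from Clique, which is $\mathsf{NP}$-hard and $\mathsf{W}[1]$-hard in the clique size~\cite{DF}.
Let a loopless graph and a clique size $k\ge3$ be given.
By adding isolated vertices, which at most doubles their number, we may take the vertex set to be $\{0,1\}^b$.
Choose a prime $q$ with $\binom k2<q\le2\binom k2$.

By interpolation, compute the multilinear polynomial $g(z,z')$ in $2b$ variables that is $0$ on pairs of adjacent vertices and $1$ on all other pairs of vertices.
It has at most $4^b$ terms.
Take variables $x_{ih}$ for $1\le i\le k$ and $1\le h\le b$, and put
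\[
z_i=(x_{i1}^{q-1},\dots,x_{ib}^{q-1}),\qquad f=\sum_{i<j}g(z_i,z_j).
\]
This is a sparse polynomial of polynomial size.
As the variables range over~$\F_q$, the tuples $z_1,\dots,z_k$ range independently over $\{0,1\}^b$.
The sum has fewer than $q$ summands, each equal to $0$ or~$1$.
So $f$ vanishes exactly when $z_1,\dots,z_k$ are pairwise adjacent.
The reduction takes polynomial time, and $q\le k^2$.
\end{proof}

An approximation with relative error $1/2$ distinguishes zero from a positive number.
Suppose $\Zeros$ could be approximated in time $\phi(q)$ times a polynomial of fixed degree, for some computable function~$\phi$.
Then Clique would have a randomised fixed-parameter algorithm.

\section{Conclusions}

We have shown that the support of a weighted automaton can be counted approximately in randomised polynomial time, although runs may cancel.
The algorithm needs no decomposition of the support into a union.
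It uses only that a vector which is spanned by $j$ disjoint sets of heavier vectors cannot carry more than a $1/j$ share of the count.
For tree automata we applied this to all columns simultaneously, and for different variable orders we combined it with recursive estimates of residuals.
For sparse polynomials, the dependence of the exponent on the field size can be removed for nonzeros but, under a standard assumption, not for zeros.

Several questions remain.
Our algorithms are randomised, and a deterministic scheme over~$\Q$ would in particular give one for DNF formulas.
The exponent in Theorem~\ref{thm:orders} grows with the number of orders, and we do not know whether this is necessary.
We also do not know whether the FPRAS for context-free grammars~\cite{MC2} extends to grammars with weights in a field.
There a word has many derivation trees of different shapes, and these can cancel each other.

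\appendix

\section{Proofs of Section~\ref{sec:prelim}}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Replace each $s_i$ by $\max(s_i,1/m)$.
This keeps the hypothesis $x_i\le s_iZ$, and the new sum is at most $S+1$.
Let $e_i=0$ if $2ks_i>1$.
Otherwise let $e_i\ge1$ be the largest integer with $2^{e_i}ks_i\le1$.
In both cases $2^{-e_i}<2ks_i$ and $2^{e_i}\le m$.

For each~$e$, split the indices with $e_i=e$ into groups of size~$2^e$, of which the last may be smaller.
Independently for each group, draw a uniform number in $\{1,\dots,2^e\}$.
Set $\xi_i=2^e$ for the member with this number, if there is one, and $\xi_i=0$ for the other members.

There is at most one incomplete group for each $e$ with $1\le e\le\log m$.
So the number of groups is at most $\sum_i2^{-e_i}+\log m\le2k(S+1)+\log m$.
This proves item~1.

Since $\E\xi_i=1$, we have $\E X=Z$.
If $Z=0$ there is nothing more to prove, so let $Z>0$.
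Groups with $e=0$ contribute a constant to~$X$.
If $e_i\ge1$, then $2^{e_i}x_i\le2^{e_i}s_iZ\le Z/k$.
Hence the other groups contribute independent random variables with values in $[0,Z/k]$, whose means add up to at most~$Z$.
The variance of each is at most $Z/k$ times its mean, so $\Var X\le Z^2/k$.
Bernstein's inequality then gives
\[
\Pr(|X-Z|>\eta Z)\le2\exp\Big(-\frac{\eta^2Z^2}{2\big(Z^2/k+\eta Z^2/(3k)\big)}\Big)\le2e^{-\eta^2k/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:martingale}]
We have $\E Z_t=Z_0$ and $\E Z_t^2\le(1+1/k)\,\E Z_{t-1}^2$.
Since $e^x-1\le2x$ for $0\le x\le1$,
\[
\Var Z_n\le\big((1+1/k)^n-1\big)Z_0^2\le(2n/k)Z_0^2 .
\]
If $Z_0=0$, then $Z_n=0$ with probability one. Otherwise the claim is Chebyshev's inequality.
\end{proof}

\section{Proofs of Section~\ref{sec:sparse}}

\begin{proof}[Proof of Lemma~\ref{lem:univariate}]
On nonzero arguments only the exponents modulo $q-1$ matter.
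Merge terms accordingly and drop those with coefficient zero.
If no term remains, the polynomial vanishes on $\F_q\setminus\{0\}$.
Otherwise it agrees there with $g(x)=\sum_{i=1}^{s'}\gamma_ix^{e_i}$, where $1\le s'\le\min(s,q-1)$, all $\gamma_i$ are nonzero, and the $e_i$ are distinct modulo $q-1$.

Let $\theta$ generate the multiplicative group, so that the elements $\theta^{e_i}$ are distinct.
For every~$h$ and $0\le j<s'$,
\[
g(\theta^{h+j})=\sum_{i=1}^{s'}\big(\gamma_i\theta^{he_i}\big)\big(\theta^{e_i}\big)^j .
\]
The Vandermonde matrix of the $\theta^{e_i}$ is invertible, so these $s'$ values are not all zero.
Thus each of the $q-1$ cyclic windows of $s'$ consecutive powers of~$\theta$ contains a nonzero of~$g$.
Each power lies in $s'$ windows, so $g$ has at least $(q-1)/s'\ge(q-1)/s$ nonzeros.
\end{proof}

\end{document}
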